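\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fU}{\mathfrak U}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\title{Complete families of K-stable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
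\maketitle

\begin{abstract}
We prove that every projective variety is the base of a smooth family of pairwise non-isomorphic K-stable Fano manifolds without automorphisms. In particular such families exist over the projective line, in contrast with K\"ahler--Einstein manifolds of non-positive Ricci curvature. The same construction gives infinitely many K-stable Fano manifolds of fixed dimension which are smooth over $\Z$.
\end{abstract}

\section{Introduction and description of the results}

Varieties are complex unless we say otherwise. Let $f\colon\cX\to T$ be a smooth projective morphism onto a projective manifold, and suppose that every fibre carries a K\"ahler--Einstein metric. We ask which bases $T$ can occur when the fibres vary.

If the Einstein constant is negative or zero, $T$ is severely restricted. A family over $\pr^1$ is isotrivial \cite{Kov,VZ}, and the base of a family of maximal variation is of general type \cite{CP,PS}. For canonically polarized fibres, the base of an effectively parametrized family is also Kobayashi hyperbolic \cite{TY}.

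If the constant is positive the fibres are Fano. The counterparts of canonically polarized manifolds are then the \emph{K-stable} Fano manifolds, that is, the K\"ahler--Einstein ones with finite automorphism group. They too form a separated Deligne--Mumford stack, whose coarse space is open in a projective scheme, the K-moduli space \cite{Xu}.

\begin{question}\label{question}
Is every smooth family of K-stable Fano manifolds over $\pr^1$ isotrivial? More generally, which projective varieties carry such a family with finite moduli map?
\end{question}

Several complete families of Fano manifolds are known; see the survey \cite{Deb}. Javanpeykar and Loughran \cite{JL} found moduli stacks of Fano threefolds which are not hyperbolic, and deduced that the Shafarevich finiteness conjecture can fail for Fano varieties. Their families have an abelian surface as base. Debarre and Kuznetsov \cite{DK} constructed complete non-isotrivial families of Gushel--Mukai manifolds. The K-stability of all such manifolds is posed as a problem in \cite[Problem 11]{XZ}. This points to the difficulty in Question \ref{question}: K-stability has to be proved for \emph{every} fibre. To our knowledge the question was open, already for $\pr^1$.

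We show that there is no restriction on the base.

\begin{theorem}\label{main}
For every $N\geq1$ there is a smooth projective morphism $\cX\to\pr^N$ such that:
\begin{enumerate}
\item every fibre is a K-stable Fano manifold of dimension $16N+60$ with trivial automorphism group;
\item the induced map from $\pr^N$ to the K-moduli space is a closed embedding.
\end{enumerate}
\end{theorem}

Restricting this family we obtain the answer to Question \ref{question}.

\begin{corollary}
Every projective variety is the base of a smooth projective family of pairwise non-isomorphic K-stable Fano manifolds without automorphisms.
\end{corollary}

The fibres are easy to describe. Let $\cA_i$ be the pull-back of $T_{\pr^3}(-2)$ from the $i$-th factor of $(\pr^3)^n$. In the projective bundle $\pr(\bigoplus\cA_i)$ we intersect $c$ relative hyperplanes. Their equations form a vector $\Phi$ in a vector space $R$, and we call $X_\Phi$ the intersection. Theorem \ref{main} follows from a bound on the set of bad equations.

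\begin{theorem}\label{codim}
Let $k:=n-c\geq2$ and $c\geq\max\{2k,k+11\}$. There is an open set $B\subset\pr(R)$, whose complement has codimension at least $k$, such that for $[\Phi]\in B$ the variety $X_\Phi$ is a K-stable Fano manifold with trivial automorphism group. The map from $B$ to the K-moduli space is smooth.
\end{theorem}

The image $M^\circ$ of $B$ is thus open in the K-moduli space. It contains many rational curves and many integral points.

\begin{theorem}\label{dense}
With the notation above, the following statements hold.
\begin{enumerate}
\item Any finite subset of $M^\circ$ lies in the image of a morphism $\pr^1\to M^\circ$.
\item The points of $M^\circ$ which come from smooth projective schemes over $\Z$ with ample anticanonical sheaf are Zariski dense.
\end{enumerate}
In particular infinitely many pairwise non-isomorphic K-stable Fano manifolds of dimension $76$ are defined over $\mathbb Q$ and have good reduction at every prime.
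\end{theorem}

Let us outline the argument. We never estimate the stability threshold of a general $X_\Phi$. In Section \ref{symmetric} we study special equations, invariant under $Sp_4^n$, which correspond to arrangements of $n$ hyperplanes in $\pr^{k-1}$. For these, $X_\Phi$ stays smooth when the arrangement degenerates, and we prove that it is K-polystable when the arrangement is stable. This produces a linear space $\pr^{k-1}\subset\pr(R)$ of K-polystable manifolds, none of which is K-stable.

A closed subset of $\pr(R)$ which misses this linear space has codimension at least $k$. So it is enough to understand a Zariski neighbourhood of it. There we deduce K-stability from the GIT stability of $\Phi$, which we control by counting dimensions (Sections \ref{git} and \ref{families}).

The reduction to a quotient by means of highest weight vectors is in the spirit of \cite{Del,IS}, and rests on Zhuang's equivariant criterion \cite{Zhu}. For the arrangement we use an argument of Fujita \cite{Fuj}.

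\section{Linear sections of a projective bundle}\label{sections}

\begin{assumption}\label{ass}
We fix integers $k\geq2$ and $c\geq\max\{2k,k+11\}$, and put $n:=c+k$ and $r:=2n+k$. Projective spaces and bundles parametrize lines.

Let $V=\C^4$ and $W=\bigwedge^2V$. Let $\cA\subset W\otimes\cO$ be the vector bundle on $\pr(V)$ with fibre $L\wedge V$ at $L$. Let $Y=\pr(V)^n$, and let $\cA_i$ and $H_i$ be the pull-backs of $\cA$ and of the hyperplane class from the $i$-th factor.
\end{assumption}

\begin{remark}\label{bott}
We have $\cA\cong T_{\pr^3}(-2)$. Hence $\det\cA=\cO(-2)$, all the cohomology of $\cA$ vanishes, and $H^0(\cA^*)=W^*$. Moreover $\Hom(\cA,\cA)=\C$ and $\Ext^j(\cA,\cA)=0$ for $j>0$.
\end{remark}

Let $R:=\Hom(W,\C^c)^{n}$. An element $\Phi=(\Phi_i)\in R$ is the same as a homomorphism $\bigoplus\cA_i\to\cO_Y^c$. Let $R^\circ\subset R$ be the open set where this homomorphism is surjective. For $\Phi\in R^\circ$ we have an exact sequence
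\begin{equation}\label{kernel}
0\longrightarrow\cK_\Phi\longrightarrow\bigoplus_{i=1}^n\cA_i\longrightarrow\cO_Y^c\longrightarrow0,
\end{equation}
with $\cK_\Phi$ locally free of rank $r$. We set $\pi\colon X_\Phi:=\pr(\cK_\Phi)\to Y$, and we call $h$ the class of $\cO(1)$. These manifolds have dimension $6n-c-1$ and form a smooth family over $\pr(R^\circ)$. Since $c_1(\cK_\Phi)=-2\sum H_i$, we get
\begin{equation}\label{canonical}
-K_{X_\Phi}=rh+2\sum H_i.
\end{equation}
This is the restriction of an ample class on $Y\times\pr(W^n)$, so $X_\Phi$ is Fano.

From (\ref{kernel}), Remark \ref{bott} and the K\"unneth formula we obtain
\begin{equation}\label{ext}
\Hom(\cK_\Phi,\cA_i)=\C,\qquad \Ext^1(\cK_\Phi,\cA_i)=0,
\end{equation}
the first space being generated by the $i$-th projection.

\subsection{Isomorphisms}

Let $G_W$ be the image of $GL(V)$ in $GL(W)$. It has dimension $16$ and contains the scalars. The group
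$$\Gamma:=GL_c\times(G_W^n\rtimes\mathfrak S_n)$$
acts on $R$: the element $(g,(\gamma_i),\sigma)$ sends $\Phi$ to the $\Phi'$ with $\Phi'_{\sigma(i)}=g\Phi_i\gamma_i^{-1}$. It induces an isomorphism $X_\Phi\to X_{\Phi'}$. The diagonal group of scalars $\C^*\subset\Gamma$ acts trivially on $R$ and on each $X_\Phi$.

\begin{lemma}\label{iso}
For $\Phi,\Phi'\in R^\circ$, every isomorphism $X_\Phi\to X_{\Phi'}$ is induced by an element of $\Gamma$.
\end{lemma}

\begin{proof}
As $r-1>3$, every morphism $\pr^{r-1}\to Y$ is constant. So the isomorphism and its inverse send fibres to fibres, and we get an automorphism of $Y$. Acting by $\Gamma$ we may assume it is the identity.

The isomorphism then comes from some $\alpha\colon\cK_\Phi\to\cK_{\Phi'}\otimes\mathcal L$, and comparing determinants shows that the line bundle $\mathcal L$ is trivial. By (\ref{ext}), $\alpha$ is the restriction of an automorphism of $\bigoplus\cA_i$ which is a scalar on each summand. On the cokernels this automorphism induces an element of $GL_c$.
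\end{proof}

\subsection{Deformations}

\begin{lemma}\label{versal}
For every $\Phi\in R^\circ$ the Kodaira--Spencer map $R\to H^1(X_\Phi,T_{X_\Phi})$ is surjective. Hence the family over $R^\circ$ is versal at each point.
\end{lemma}

\begin{proof}
Write $X=X_\Phi$ and $J=\pr(\bigoplus\cA_i)$. The normal bundle of $X$ in $J$ is $\cO_X(h)^c$, with space of sections $\Hom(\cK_\Phi,\cO_Y^c)$. The space $R$ surjects onto it because $H^1(\cO_Y)=0$. So it suffices to prove that $H^1(X,T_J|_X)=0$.

We have $H^1(X,\pi^*T_Y)=H^1(Y,T_Y)=0$. The relative Euler sequence
$$0\longrightarrow\cO_X\longrightarrow\bigoplus\pi^*\cA_i(h)\longrightarrow T_{J/Y}|_X\longrightarrow0$$
gives $H^1(T_{J/Y}|_X)=0$, by (\ref{ext}) and the vanishing of $H^2(\cO_X)$. Versality follows since $R^\circ$ is smooth.
\end{proof}

\section{Symmetric sections and hyperplane arrangements}\label{symmetric}

Fix a symplectic form $\theta\in W^*$ and let $G:=Sp(V,\theta)^n$. To a linear map $\Lambda\colon\C^n\to\C^c$, with columns $\lambda_i$, we associate the $G$-invariant element
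$$\Phi_\Lambda:=(\lambda_1\theta,\dots,\lambda_n\theta)\in R.$$
We call $\Lambda$ \emph{stable} if
\begin{equation}\label{stablematrix}
\dim\Lambda(\C^I)>\frac cn|I|\qquad\text{for all }\ \emptyset\neq I\subsetneq\{1,\dots,n\}.
\end{equation}

\begin{lemma}\label{linear}
There is a $k$-dimensional vector space of maps $\Lambda$ whose non-zero elements are all stable.
\end{lemma}

\begin{proof}
It is enough to see that the closed cone of non-stable maps has codimension at least $k$. Fix $I$, and let $i=|I|$ and $j=\lfloor ci/n\rfloor<c$. Condition (\ref{stablematrix}) fails in codimension $e(c-j)$, where $e=i-j=\lceil ki/n\rceil$ lies between $1$ and $k$. If $e=k$ we are done. Otherwise $c-j\geq c(k-e)/k\geq2(k-e)$, so $e(c-j)\geq2(k-1)\geq k$.
\end{proof}

In the rest of this section $\Lambda$ is stable. Taking $|I|=n-1$ in (\ref{stablematrix}) shows that $\Lambda$ is surjective, and that the coordinates of $\C^n$ restrict to non-zero linear forms $\ell_i$ on $U:=\ker\Lambda\cong\C^k$. Let $D_i\subset\pr(U)$ be the hyperplane $\ell_i=0$.

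\begin{lemma}\label{klt}
The pair $(\pr(U),\frac kn\sum D_i)$ is klt.
\end{lemma}

\begin{proof}
By the formula of Musta\c t\u a and Teitler (see \cite[Theorem 1.4]{Fuj}), we must check that a non-empty intersection contained in exactly $m\geq1$ of the $D_i$ has codimension greater than $km/n$. Such an intersection is $\pr(U\cap\C^I)$ with $|I|=n-m>0$. By (\ref{stablematrix}) we have $\dim(U\cap\C^I)<k|I|/n$, which is the required inequality.
\end{proof}

As $\theta$ is non-degenerate, $\theta\colon\cA\to\cO$ is surjective. Its kernel $\cN$ has rank $2$, and $\pr(\cN)$ is the flag variety of $Sp_4$. Thus $\Phi_\Lambda\in R^\circ$, and $\cK:=\cK_{\Phi_\Lambda}$ fits in a $G$-equivariant sequence
\begin{equation}\label{extension}
0\longrightarrow\bigoplus\cN_i\longrightarrow\cK\longrightarrow U\otimes\cO_Y\longrightarrow0.
\end{equation}
We write $X=\pr(\cK)$. There is a dominant rational map $X\dashrightarrow\pr(U)$.

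\subsection{Invariant valuations}

For a prime divisor $E$ over $X$ and $v=\mathrm{ord}_E$, let $A(v)$ be the log discrepancy. Let $S(v)$ be the expected vanishing order of $-K_X$. It is the limit of $1/m$ times the mean of $v$ on a basis of $H^0(-mK_X)$ compatible with the filtration defined by $v$ \cite{BJ}. We use the following criterion \cite[Corollary 4.14]{Zhu}.

\begin{theorem}[Zhuang]\label{zhuang}
Let a reductive group $G$ act on a Fano manifold $X$. If $A(\mathrm{ord}_E)>S(\mathrm{ord}_E)$ for every $G$-invariant prime divisor $E$ over $X$, then $X$ is K-polystable.
\end{theorem}

Let $v=\mathrm{ord}_E$ be $G$-invariant. As $G$ is transitive on $Y$, the divisor $E$ dominates $Y$. Write $W^*=\C\theta\oplus P$, where $P$ is the irreducible $5$-dimensional representation of $Sp_4$. The sheaf $\cO_X(h)$ is generated by $U^*$ and by $n$ copies $P_1,\dots,P_n$ of $P$. We attach to $v$ the following data.
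\begin{itemize}
\item The common value $s_i$ of $v$ on the non-zero elements of $P_i$.
\item The minimum $\mu$ of $v$ on $U^*$.
\item The restriction $w$ of $v$ to the function field of $\pr(U)$.
\end{itemize}
The valuation $w$ is trivial or divisorial. We write $A(w)$ for its log discrepancy on $\pr(U)$ and $S(w)$ for the expected vanishing order of $\cO_{\pr(U)}(1)$; both are zero if $w$ is trivial. For $g\in\Sym^jU^*$ we have $v(g)=j\mu+w(g)$. Moreover
\begin{equation}\label{cone}
\min\{\mu,s_1,\dots,s_n\}=0,\qquad s_i\leq v(\ell_i)=\mu+w(D_i).
\end{equation}
The inequality holds because the Pl\"ucker relation expresses $\ell_i^2$ as a quadratic polynomial in elements of $P_i$.

\begin{lemma}\label{A}
We have $A(v)\geq A(w)+k\mu+2\sum s_i$.
\end{lemma}

\begin{proof}
We can compute $A(v)$ on the generic fibre of $\pi$, a projective space over $\C(Y)$. By (\ref{extension}), it has homogeneous coordinates $u_1,\dots,u_k\in U^*$ and $p_{i1},p_{i2}\in P_i$ for $1\leq i\leq n$. We choose $u_1$ with $v(u_1)=\mu$.

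Suppose that $w$ is a multiple of $\mathrm{ord}_F$, for a divisor $F$ on a smooth model of $\pr(U)$. Let $y_1,\dots,y_{k-1}$ be local coordinates at a general point of $F$, with $F=\{y_1=0\}$. Define the rational function $\psi$ on $\pr(U)$ by
$$\bigwedge_j d\log y_j=\psi\bigwedge_{j\geq2}d(u_j/u_1).$$
The left side has a simple pole along $F$, so $w(\psi)=-A(w)$. If $w$ is trivial we take $y_j=u_{j+1}/u_1$, and the same equality holds.

Let $\Omega$ be the generator of the canonical sheaf of the generic fibre twisted by $\cO(r)$. Up to a factor in $\C(Y)^*$ we have
$$\bigwedge_j d\log y_j\wedge\bigwedge_{i,j}d\log(p_{ij}/u_1)=\frac{\psi\,\Omega}{u_1^k\prod_{i,j}p_{ij}}.$$
A wedge of logarithmic differentials has at most a simple pole along $E$. Therefore $A(v)+v(\psi)-k\mu-2\sum s_i\geq0$.
\end{proof}

\begin{lemma}\label{S}
There is a number $a$, depending only on $n$ and $k$, such that $0<a<k/n$ and
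$$S(v)=(2+a)\sum s_i+(k-na)\bigl(\mu+S(w)\bigr).$$
\end{lemma}

\begin{proof}
Let $\varpi_1,\varpi_2$ be the highest weights of $V^*$ and $P$. By the Borel--Weil theorem, for $l,b\geq0$ the bundle $(\Sym^b\cN^*)(l)$ has no higher cohomology. Its sections form the irreducible $Sp_4$-module $V_{l,b}$ of highest weight $l\varpi_1+b\varpi_2$, and
$$\dim V_{l,b}=\tfrac16(l+1)(b+1)(l+b+2)(l+2b+3).$$
From (\ref{canonical}) and (\ref{extension}) we get an isomorphism of $G$-modules
$$H^0(X,-mK_X)\cong\bigoplus_{|b|\leq mr}V_{2m,b_1}\otimes\dots\otimes V_{2m,b_n}\otimes\Sym^{mr-|b|}U^*,$$
where $b\in\Z_{\geq0}^n$ and $|b|=\sum b_i$.

Let $x_i\in H^0(H_i)$ and $p_i\in P_i$ be highest weight vectors. By counting dimensions, the highest weight vectors of the summand indexed by $b$ are exactly the sections
$$g\prod_i x_i^{2m}p_i^{b_i},\qquad g\in\Sym^{mr-|b|}U^*.$$
Since $v(x_i)=0$, the value of $v$ on this section is
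$$\sum b_is_i+(mr-|b|)\mu+w(g).$$
The filtration defined by $v$ consists of $G$-submodules, so it is determined by these values. We now divide $b$ by $m$ and let $m\to\infty$. We obtain
$$S(v)=\bar b\sum s_i+(r-n\bar b)\bigl(\mu+S(w)\bigr),$$
where $(\bar b,\dots,\bar b)$ is the barycentre of the simplex $\{b_i\geq0,\ |b|\leq r\}$ for the density
$$(r-|b|)^{k-1}\prod_i b_i(b_i+1)(b_i+2).$$
Put $a=\bar b-2$. Then $k-na=r-n\bar b>0$.

It remains to show that $a>0$. Write $b=t\xi$ with $|\xi|=1$. For fixed $\xi$, the density of $t\in[0,r]$ is proportional to
$$t^{2n-1}(r-t)^{k-1}\prod_i(t\xi_i+1)(t\xi_i+2).$$
Without the last product, the mean of $t$ would be $2nr/(2n+k)=2n$. The product is strictly increasing in $t$, so the actual mean is larger. Averaging over $\xi$ gives $n\bar b>2n$.
\end{proof}

\subsection{A polystability result}

\begin{proposition}\label{polystable}
If $\Lambda$ is stable, then $X_{\Phi_\Lambda}$ is K-polystable.
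\end{proposition}

\begin{proof}
Let $v$ be as above. Lemmas \ref{A} and \ref{S} give
\begin{align*}
A(v)-S(v)\ \geq\ &\Bigl(1-\frac{na}k\Bigr)\bigl(A(w)-kS(w)\bigr)
+\frac{na}k\Bigl(A(w)-\frac kn\sum w(D_i)\Bigr)\\
&+a\sum\bigl(\mu+w(D_i)-s_i\bigr).
\end{align*}
We treat the first two terms as in \cite{Fuj}. The first is non-negative because $\pr(U)$ is K-semistable. The second is non-negative by Lemma \ref{klt}, and positive unless $w$ is trivial. The third is non-negative by (\ref{cone}).

If all three vanish, then $w$ is trivial and $s_i=\mu$ for all $i$. By (\ref{cone}) these numbers are zero, so $S(v)=0<A(v)$. Hence $A(v)>S(v)$ in every case, and Theorem \ref{zhuang} applies.
\end{proof}

\section{Stability of the equations}\label{git}

Consider the reductive group
$$\Gamma_0:=\Bigl\{(g,(\gamma_i))\in SL_c\times G_W^n\ :\ \prod\det\gamma_i=1\Bigr\}.$$
GIT stability refers to its action on $\pr(R)$. The stable and semistable loci are $\Gamma$-invariant, and a $\Gamma$-orbit in $\pr(R)$ is a finite union of $\Gamma_0$-orbits.

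For $\Phi\in R$ put $W_i:=\Phi_i(W)$. We consider the following conditions.
\begin{itemize}
\item[(a)] The map $(\Phi_i,\Phi_j)\colon W\oplus W\to\C^c$ is injective for all $i\neq j$.
\item[(b)] For every subspace $0\neq E\subsetneq\C^c$ we have $\sum\dim(E\cap W_i)<\frac{6n}c\dim E$.
\item[(c)] The stabilizer of $\Phi$ in $\Gamma$ is $\C^*$.
\end{itemize}

\subsection{The numerical criterion}

The next argument is the usual one for quiver representations \cite{King}.

\begin{lemma}\label{HM}
\begin{enumerate}
\item If $\Phi$ satisfies {\rm(a)} and {\rm(b)}, it is GIT stable.
\item If $\Lambda$ is stable, then $\Phi_\Lambda$ is GIT semistable.
\end{enumerate}
\end{lemma}

\begin{proof}
A one-parameter subgroup of $\Gamma_0$ defines gradings of $W^n$ and of $\C^c$, each with mean weight zero. For $t\in\mathbb R$, let $F^t$ denote the sum of the weight spaces of weight at least $t$.

(1) Suppose that $\Phi$ has a limit at $0$. Then $\Phi(F^tW^n)\subset F^t\C^c$ for all $t$. By (a) and (b),
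$$\frac{\dim F^tW^n}{6n}\leq\frac{\dim F^t\C^c}{c},$$
with equality only if both sides are $0$ or both are $1$. The integral over $t$ of the difference of the two sides is the difference of the mean weights, which is zero. So equality always holds. All weights are then equal, and the subgroup is trivial.

(2) Suppose that $\Phi_\Lambda$ tends to zero. Let $\tau_i$ be the mean weight on the $i$-th copy of $W$, so that $\sum\tau_i=0$. On this copy the action is diagonal in a basis $e_j\wedge e_l$ coming from a basis of $V$. The Pfaffian of $\theta$ is non-zero, so after reordering $\theta(e_1\wedge e_2)\theta(e_3\wedge e_4)\neq0$. One of these two bivectors has weight at least $\tau_i$.

Hence there is $\varepsilon>0$ with $\lambda_i\in F^{\tau_i+\varepsilon}\C^c$ for all $i$. By (\ref{stablematrix}) and the surjectivity of $\Lambda$,
$$\frac{\#\{i:\tau_i\geq t\}}{n}\leq\frac{\dim F^{t+\varepsilon}\C^c}{c}\qquad\text{for all }t.$$
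Integrating the difference gives $0\leq-\varepsilon$, a contradiction.
\end{proof}

\subsection{A dimension count}

\begin{lemma}\label{count}
Conditions {\rm(a)}, {\rm(b)} and {\rm(c)} hold outside a closed cone of codimension at least $k$ in $R$.
\end{lemma}

\begin{proof}
Condition (a) fails in codimension $c-11\geq k$. From now on we assume it. The map $\Phi\mapsto(W_i)$ to $Gr(6,c)^n$ is then smooth.

Suppose that (b) fails for $E$ of dimension $j$. Let $d_i=\dim(E\cap W_i)$ and $d=\sum d_i$, so $d\geq6nj/c\geq6j$. For fixed $E$, the $i$-th incidence condition has codimension $d_i(c-j-6+d_i)$. By convexity,
$$\sum d_i(6-d_i)\leq d\Bigl(6-\frac dn\Bigr)\leq\frac{6d(c-j)}c\leq\frac{d(c-j)}2.$$
Letting $E$ vary, we get codimension at least
$$\frac{d(c-j)}2-j(c-j)\geq2j(c-j)\geq k.$$

Finally suppose that (a) and (b) hold and (c) fails. By Lemma \ref{HM} the stabilizer is finite modulo $\C^*$. So it contains an element $(g,(\gamma_i),\sigma)\notin\C^*$ whose $p$-th power is $1$, for a prime $p$. In particular $g$ is diagonalizable.

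Assume first that $\sigma=1$, so that $g$ preserves each $W_i$. If $g$ is not a scalar, we can write $\C^c=E\oplus E'$ compatibly with all the $W_i$. Adding the inequalities (b) for $E$ and $E'$ gives $6n<6n$. If $g$ is a scalar, then by (a) each $\gamma_i$ is the same scalar, and our element lies in $\C^*$. Both cases are impossible, so $\sigma$ has order $p$.

Let $c-e$ be the largest dimension of an eigenspace of $g$. If $\sigma(i)\neq i$, then $W_i\cap gW_i=0$ by (a), so $W_i$ contains no eigenvector. Hence $e\geq6$. Now fix $g$ and $\sigma$, and count the conditions on $\Phi$.
\begin{itemize}
\item If $\sigma(i)=i$, then $g\Phi_i=\Phi_i\gamma_i$. For given $\gamma_i$ the solutions form a space of dimension at most $6(c-e)$. This index imposes at least $6e-16\geq3e$ conditions.
\item On a cycle of length $p$, one of the $\Phi_i$ determines each of the others up to $16$ parameters. This cycle imposes at least $(p-1)(6c-16)\geq p(3c-8)\geq\frac73pe$ conditions.
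\end{itemize}
The total is at least $\frac73en$. As $p\leq n$, the element $g$ varies in finitely many conjugacy classes, each of dimension at most $c^2-(c-e)^2\leq2ec$. So the codimension is at least $\frac73en-2ec\geq k$.
\end{proof}

\section{Complete families and integral points}\label{families}

\subsection{The K-stable locus}

Let $\fM$ be the stack of K-semistable Fano varieties with the dimension and volume of the $X_\Phi$. We recall the facts we need; see \cite{ABHLX,BLX} and the book \cite{Xu}.
\begin{itemize}
\item K-semistability is an open condition, and $\fM$ is an Artin stack of finite type with a projective good moduli space $q\colon\fM\to M$.
\item The map $q$ is closed. Each of its fibres contains exactly one closed point, which is the unique K-polystable variety in that fibre.
\item A K-polystable variety with finite automorphism group is K-stable. Over the open set of K-stable varieties with trivial automorphism group, $q$ is an isomorphism.
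\end{itemize}

\begin{proof}[Proof of Theorem \ref{codim}]
Let $B_0\subset\pr(R^\circ)$ be the open set of those $[\Phi]$ which are GIT semistable and for which $X_\Phi$ is K-semistable. By Lemma \ref{versal} the map $B_0\to\fM$ is smooth, so its image $\fU$ is open. Define the open set
$$B_1:=\bigl\{[\Phi]\in B_0\ :\ q([X_\Phi])\notin q(\fM\setminus\fU)\bigr\}.$$

Let $\Lambda$ be stable. By Proposition \ref{polystable} and Lemma \ref{HM}, $[\Phi_\Lambda]$ lies in $B_0$ and gives a closed point of $\fM$. A closed subset of $\fM$ which meets a fibre of $q$ contains its closed point. Hence $[\Phi_\Lambda]\in B_1$. By Lemma \ref{linear}, $B_1$ contains a linear space $\pr^{k-1}$. The closed set $\pr(R)\setminus B_1$ is disjoint from it, and so has codimension at least $k$.

Let $B$ be obtained from $B_1$ by removing the closed set of Lemma \ref{count}. Its complement still has codimension at least $k$. Let $[\Phi]\in B$. By (c) and Lemma \ref{iso}, $X_\Phi$ has trivial automorphism group.

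By the definition of $B_1$, the K-polystable degeneration of $X_\Phi$ lies in $\fU$. So it is $X_\Psi$ for some $[\Psi]\in B_0$. Every neighbourhood of $[\Psi]$ in $B_0$ has open image in $\fM$, and therefore contains a point $[\Phi']$ with $X_{\Phi'}\cong X_\Phi$. By Lemma \ref{iso}, $[\Psi]$ lies in the closure of the orbit $\Gamma[\Phi]$.

Now $[\Phi]$ is GIT stable by Lemma \ref{HM}, so this orbit is closed in the GIT semistable locus. Hence $[\Psi]\in\Gamma[\Phi]$, and $X_\Phi\cong X_\Psi$ is K-polystable. Having no automorphisms, it is K-stable. Finally $B\to M$ is smooth, because $B\to\fM$ is smooth and $q$ is an isomorphism over the image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=N+1$ and $c=2N+11$. Then $n=3N+12$ and $\dim X_\Phi=16N+60$. By Theorem \ref{codim}, a general linear space $\pr^N\subset\pr(R)$ lies in $B$. We restrict the family to it, and (1) follows.

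For (2), let $s=\dim\pr(R)=6nc-1$. By Lemma \ref{iso}, the fibres of the smooth map $B\to M$ have dimension $t\leq c^2+16n$. So the subschemes of length two contained in a fibre form a family of dimension at most $s+t$. Containing a given subscheme of length two imposes $2(s-N)$ conditions on a linear space $\pr^N$. Since
$$t+2N<n(c+18)<s,$$
a general $\pr^N$ contains none of them. The map $\pr^N\to M$ is then proper, injective and unramified, hence a closed embedding.
\end{proof}

\begin{remark}
For canonically polarized manifolds, hyperbolicity is proved in \cite{TY} through a negatively curved Finsler metric built from the Weil--Petersson metric. The manifold $M^\circ$ contains smooth rational curves, so it carries no such metric. By the Gauss--Bonnet theorem, its Weil--Petersson metric has positive holomorphic sectional curvature at some point of each of these curves.
\end{remark}

\subsection{Rational curves and integral points}

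We need the sieve of Ekedahl \cite{Eke}, in the following form.

\begin{theorem}[Ekedahl]\label{sieve}
Let $Z\subset\mathbb A^m_\Z$ be a closed subscheme such that $Z_{\mathbb Q}$ has codimension at least $2$, and $Z(\mathbb F_p)\neq\mathbb F_p^m$ for every prime $p$. Then the points of $\Z^m$ which lie outside $Z$ modulo every prime have positive density.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{dense}]
(1) Lift the given points to $\Phi^1,\dots,\Phi^m$ in the cone over $B$. The complement $C\subset R$ of this cone has codimension at least $2$. Choose pairwise independent vectors $t_1,\dots,t_m\in\C^2$. Consider the affine space of $R$-valued binary forms of degree $m$ taking the value $\Phi^j$ at $t_j$ for all $j$.

Evaluation at any vector not proportional to a $t_j$ is a surjective affine map to $R$. So the forms taking a value in $C$ at a given point of $\pr^1$ have codimension at least $2$. A general form therefore defines a morphism $\pr^1\to B$ through the given points.

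(2) The construction of Section \ref{sections} makes sense over $\Z$. Let $Z\subset R_\Z$ be the closed set where $\bigoplus\cA_i\to\cO^c$ is not surjective. By Theorem \ref{codim}, $Z_{\mathbb Q}$ has codimension at least $2$. If $\theta$ is the standard symplectic form and $\Lambda$ is a coordinate projection, then $\Phi_\Lambda$ lies outside $Z$ modulo every prime.

By Theorem \ref{sieve}, the integral $\Phi$ with this last property are Zariski dense in $R$. For each of them $\pr(\cK_\Phi)$ is a projective bundle over $(\pr^3_\Z)^n$, and its anticanonical sheaf is ample by (\ref{canonical}). Those lying over $B$ have dense image in $M^\circ$.

For the last statement take $k=2$ and $c=13$. Then $M^\circ$ has positive dimension by Theorem \ref{main}.
\end{proof}

\begin{remark}
Our manifolds have Picard number $n+1$, and we have not tried to minimize their dimension. We do not know whether Theorem \ref{main} holds with fibres of Picard number one.
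\end{remark}

\begin{thebibliography}{99}

\bibitem{ABHLX} J. Alper, H. Blum, D. Halpern-Leistner, C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).

\bibitem{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem{BLX} H. Blum, Y. Liu, C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{Deb} O. Debarre, \emph{Complete families of smooth projective manifolds}, notes available on the author's web page.

\bibitem{DK} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: moduli}, Internat. J. Math. 31 (2020); arXiv:1812.09186.

\bibitem{Del} T. Delcroix, \emph{K-stability of Fano spherical varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

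\bibitem{Eke} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).

\bibitem{Fuj} K. Fujita, \emph{K-stability of log Fano hyperplane arrangements}, J. Algebraic Geom. 30 (2021); arXiv:1709.08213.

\bibitem{IS} N. Ilten, H. S\"u\ss, \emph{K-stability for Fano manifolds with torus action of complexity 1}, Duke Math. J. 166 (2017).

\bibitem{JL} A. Javanpeykar, D. Loughran, \emph{Good reduction of Fano threefolds and sextic surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 18 (2018); arXiv:1512.07189.

\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem{Kov} S. Kov\'acs, \emph{Algebraic hyperbolicity of fine moduli spaces}, J. Algebraic Geom. 9 (2000).

\bibitem{PS} M. Popa, C. Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. 208 (2017).

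\bibitem{TY} W.-K. To, S.-K. Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. 181 (2015).

\bibitem{VZ} E. Viehweg, K. Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. 10 (2001).

\bibitem{Xu} C. Xu, \emph{K-stability of Fano varieties}, New Mathematical Monographs 50, Cambridge University Press, 2025.

\bibitem{XZ} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem{Zhu} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
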